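\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\vp}{\varphi}

\begin{document}

\title[The subgroups $\PSL_2(p)$ in good characteristic]{The subgroups $\PSL_2(p)$ of simple algebraic groups\\ in good characteristic}
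\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bar G$ be an adjoint simple algebraic group over an algebraically closed field of good characteristic $p\geqs 5$. We classify all subgroups $\PSL_2(p)$ of $\bar G$ up to conjugacy, with no hypothesis on their unipotent elements or on complete reducibility. The classes correspond to pairs consisting of an even nilpotent element $e\ne0$ with $e^{[p]}=0$ and a nilpotent orbit, containing $e$ in its closure, in a cyclic grading defined by $e$. The proof rests on a rigidity theorem and a non-linear Green correspondence, both valid for $\PSL_2(q)$ with $q\geqs4$ any power of $p$. As an application, we determine the subgroups $\PSL_2(p)$ containing a regular unipotent element in every type. This explains the two exceptions in a theorem of Burness and Testerman.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

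Let $\bar G$ be an adjoint simple algebraic group over an algebraically closed field $K$ of good characteristic $p>0$. Testerman \cite{T} showed that each element of order $p$ in $\bar G$ lies in a connected subgroup of type $A_1$, and Seitz \cite{Seitz} singled out a canonical class of such overgroups. For the study of finite groups of Lie type one needs to know what happens when the element is replaced by a subgroup $\PSL_2(q)$, with $q$ a power of $p$. Which of these subgroups lie in an $A_1$, and what do the others look like?

Seitz and Testerman \cite{ST1} proved that a subgroup $\PSL_2(q)$ lying in no proper parabolic subgroup does lie in an $A_1$, provided that $\bar G$ is classical or $p$ is large (for $E_8$ they need $p>113$). Liebeck and Seitz \cite{LS} dealt with large $q$. The case $q=p$ has proved difficult. It is settled in \cite{ST2} when the unipotent elements are semiregular and the subgroup extends to ${\rm PGL}_2(p)$. Craven \cite{Craven} treats the subgroups relevant to the maximal subgroup problem for $F_4$, $E_6$ and $E_7$, leaving a few cases in $E_7$, but does not treat $E_8$. With the help of computer calculations, Burness and Testerman \cite{BT} determined the subgroups $\PSL_2(p)$ of exceptional groups that contain a regular unipotent element. These lie in an $A_1$, except for some examples in parabolic subgroups of $E_6$ for $p=13$ and of $E_7$ for $p=19$.

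Here we classify all subgroups $\PSL_2(p)$, including those in parabolic subgroups. It is convenient to pass to covering groups. \emph{For the rest of the paper, $G$ is a simply connected semisimple group over $K$, the prime $p$ is good for $G$, and $X=\SL_2(q)$ with $q\geqs4$ a power of $p$.} Write $\g={\rm Lie}(G)$, let $\bar G$ be the adjoint group, and put
\[
u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad t(b)=\begin{pmatrix}b&0\\0&b^{-1}\end{pmatrix}.
\]
We call a homomorphism $\vp:X\to G$ \emph{even} if $\vp(-1)\in Z(G)$. The group $X$ is perfect and its Schur multiplier is a $p$-group, so every homomorphism $\PSL_2(q)\to\bar G$ has a unique even lift. The \emph{semisimplification} of $\vp$ is obtained by projecting to a Levi factor of a minimal parabolic subgroup containing $\vp(X)$. It is $G$-completely reducible and is well defined up to conjugacy.

Let $\cN_1=\{e\in\g\mid e^{[p]}=0\}$. For each $e\in\cN_1$ fix an optimal homomorphism $\psi_e:\SL_2(K)\to G$, so that $\psi_e(u(a))=\exp(ae)$ (see Section \ref{ss:opt}). We say that $e$ is \emph{even} if $\psi_e(-1)\in Z(G)$; equivalently, its weighted Dynkin diagram has only the labels $0$ and $2$. Let $\F_p^\times=\la\xi\ra$ and define
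\[
s_e=\psi_e(t(\xi)),\qquad \cN(e)=\{f\in\cN_1\mid \Ad(s_e)f=\xi^2f\}.
\]
Finally, let $\Omega(e)$ be the set of $C_G(s_e)$-orbits on $\cN(e)$ whose closure contains $e$.

\begin{theorem}\label{t:main}
Suppose $q=p\geqs5$, and let $\mathcal E$ be a set of representatives of the even $G$-orbits in $\cN_1$.
\begin{itemize}
\item[{\rm (i)}] For each $e\in\mathcal E$ and $\cO\in\Omega(e)$ there is an even homomorphism $\vp=\vp_{e,\cO}:X\to G$ with semisimplification $\psi_e|_X$ such that $\vp(t(\xi))=s_e$ and $\vp(u(1))\in\exp(\cO)$. It is unique up to conjugacy.
\item[{\rm (ii)}] Every even homomorphism $X\to G$ is conjugate to exactly one $\vp_{e,\cO}$.
\item[{\rm (iii)}] $\vp_{e,\cO}$ is $G$-completely reducible if and only if $e\in\cO$, and then it is conjugate to $\psi_e|_X$. It is $G$-irreducible if and only if, in addition, $e$ is distinguished.
\item[{\rm (iv)}] The images in $\bar G$ of the $\vp_{e,\cO}$ with $e\neq0$ represent the conjugacy classes of subgroups $\PSL_2(p)$ of $\bar G$, without repetition.
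\end{itemize}
\end{theorem}

\begin{remark}\label{r:main}
We add some comments on Theorem \ref{t:main}.
\begin{itemize}
\item[{\rm (a)}] The members of $\Omega(e)$ are nilpotent orbits in a cyclically graded Lie algebra in the sense of Vinberg, and they are finite in number (see \cite{Levy}). For $G=\SL_n(K)$ they are classes of nilpotent representations of a cyclic quiver.
\item[{\rm (b)}] Arbitrary homomorphisms reduce to even ones. If $z=\vp(-1)$, then $H=C_G(z)$ is connected reductive and $p$ is good for $H$. Moreover, $\vp$ lifts uniquely to an even homomorphism into the simply connected cover of $[H,H]$.
\item[{\rm (c)}] By part (iii), every subgroup $\PSL_2(p)$ of $\bar G$ lies in a proper parabolic subgroup or in an $A_1$. This applies, for example, to $E_8$ for all $p\geqs7$.
\item[{\rm (d)}] We say nothing about bad primes, and for $q>p$ we do not classify the completely reducible homomorphisms.
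\end{itemize}
\end{remark}

The two main tools hold for all $q$. Let $B$ be the upper triangular subgroup of $X$ and let $C$ be a cyclic subgroup of order $q+1$.

\begin{theorem}\label{t:rigid}
Two even homomorphisms $X\to G$ are conjugate if and only if their restrictions to $B$ are conjugate and their restrictions to $C$ are conjugate.
\end{theorem}

\begin{theorem}\label{t:green}
Let $\sigma:X\to G$ be even and $G$-completely reducible. Restriction to $B$ induces a bijection from the classes of homomorphisms $X\to G$ with semisimplification $\sigma$ to the classes of homomorphisms $B\to G$ whose closure contains $\sigma|_B$.
\end{theorem}

For modules, statements of this kind follow from the Green correspondence and Brauer characters \cite{Alp}. The point here is that they hold for every $G$, where direct sum decompositions are not available.

We give two applications. In both, $G$ is simple with Coxeter number $h$, and $p\geqs5$. The first sharpens the theorem of \cite{ST1} for $q=p$, and it needs no irreducibility hypothesis.

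\begin{corol}\label{c:jm}
If $p\geqs h+2$, then every subgroup $\PSL_2(p)$ of $\bar G$ lies in a subgroup of type $A_1$. The conjugacy classes of these finite subgroups correspond bijectively to the non-zero even nilpotent orbits in $\g$.
\end{corol}

\begin{corol}\label{c:reg}
Suppose $p\geqs h$. There is one class of subgroups $\PSL_2(p)$ of $\bar G$ that contain a regular unipotent element and lie in a subgroup of type $A_1$. The other classes containing a regular unipotent element are as follows.
\begin{itemize}
\item[{\rm (i)}] If $p>h+1$, there are none.
\item[{\rm (ii)}] If $p=h+1$, there are $|Z(G)|-1$. There is one for each simple root with coefficient $1$ in the highest root, and it lies in the corresponding maximal parabolic subgroup.
\item[{\rm (iii)}] If $p=h$, then $G=\SL_p(K)$ and there is one.
\end{itemize}
\end{corol}

The exceptions found in \cite{BT} are the cases $E_6$ and $E_7$ of part (ii). For $E_6$ we obtain two $\bar G$-classes, one for each class of $D_5$-parabolic subgroups, and a graph automorphism interchanges them. So the uniqueness assertion in \cite[Theorem 1]{BT} holds up to ${\rm Aut}(\bar G)$ in this case.

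Let us outline the proofs. A homomorphism $X\to G$ is the same thing as an $X$-equivariant structure on the trivial $G$-bundle over $\bP^1$, and $B$ and $C$ are the non-central point stabilizers. In Section \ref{s:rigid} we join two such bundles with the same local behaviour by a family over $\bA^1$, following the usual proof that moduli stacks of $G$-bundles are connected (see \cite{Hein}). A tangent space argument, as in Slodowy's work \cite{Slo} on K\"ulshammer's question, then gives Theorem \ref{t:rigid}. (Lusztig's study \cite{Lus} of homomorphisms from ${\rm Alt}_5$ is a precedent in characteristic zero.) Theorem \ref{t:green} follows in Section \ref{s:green}. In Section \ref{s:irr} we take $q=p$ and attach to $\vp$ a cocharacter $\eta$, which measures its distance from an optimal homomorphism. For irreducible $\vp$, Kempf's instability theorem gives a bound that forces $\eta=0$. The proofs are completed in Section \ref{s:final}.

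\section*{Notation}
We write $U=\{u(a)\mid a\in\F_q\}$. Cocharacters of a torus are written additively, and rational multiples are allowed. The symbols $(\,,\,)$ and $|\cdot|$ refer to a Weyl-invariant inner product on them. If $\tau$ is a cocharacter and $V$ is a $G$-module, then $V(j)$ is the weight space of weight $j$, and $V(\geqs j)=\bigoplus_{i\geqs j}V(i)$. A homomorphism is called $G$-irreducible, or $G$-completely reducible, if its image has this property.

\section{Preliminaries}\label{s:prel}

\subsection{Homomorphisms from finite groups}
For a finite group $\Gamma$, the group $G$ acts by conjugation on the affine scheme $\Hom(\Gamma,G)$.

\begin{prop}\label{p:git}
The closed orbits in $\Hom(\Gamma,G)$ are those of the $G$-completely reducible homomorphisms, and the unique closed orbit in the closure of $G\cdot\vp$ is that of the semisimplification of $\vp$. The homomorphisms with a given semisimplification form an open set. If $p\nmid|\Gamma|$, then every orbit is closed.
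\end{prop}

\begin{proof}
See \cite{BMR} for the first and last assertions. By \cite[Theorem 1.2]{Martin} there are only finitely many closed orbits. So the quotient $\Hom(\Gamma,G)/\!/G$ is finite, and the fibres of the quotient map are open.
\end{proof}

The Sylow $p$-subgroup $U$ of $X$ has normalizer $B$, and it meets its other conjugates trivially. Hence for every $KX$-module $M$, restriction gives isomorphisms
\begin{equation}\label{e:TI}
H^i(X,M)\cong H^i(B,M)\qquad(i\geqs1).
\end{equation}

\subsection{Optimal homomorphisms}\label{ss:opt}
We recall some standard results on nilpotent elements in good characteristic; see \cite{Jan,McN,Seitz}.
\begin{itemize}
\item[(N1)] The unipotent radical of $C_G(e)$ permutes the cocharacters associated to a nilpotent element $e$ simply transitively. If $\tau$ is one of them, then $C_G(e)\cap C_G(\tau)$ is a Levi factor of $C_G(e)$.
\item[(N2)] If $e\in\cN_1$ and $\tau$ is associated to $e$, then the weights of $\tau$ on $\g$ lie in $[2-2p,2p-2]$. There is a unique homomorphism $\psi:\SL_2(K)\to G$ such that $\psi(t(b))=\tau(b)$ and $a\mapsto\psi(u(a))$ has tangent vector $e$. It is called \emph{optimal}, and its image is $G$-completely reducible.
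\item[(N3)] There is a Springer isomorphism $\exp$, from the nilpotent variety to the unipotent variety, with $\psi(u(a))=\exp(ae)$ in (N2). It maps $\cN_1$ onto $\{g\mid g^p=1\}$. For each Borel subgroup, it maps the Lie algebra of the unipotent radical onto that radical. See \cite{Sob,BBMR}.
\item[(N4)] Let $H$ be a connected reductive subgroup of maximal rank with $e\in{\rm Lie}(H)$. A cocharacter of $H$ is associated to $e$ in $H$ if and only if it is associated to $e$ in $G$ \cite{FR}.
\end{itemize}

\begin{lem}\label{l:B}
Suppose $q=p\geqs5$.
\begin{itemize}
\item[{\rm (i)}] The rule $\beta(t(\xi))=s$, $\beta(u(a))=\exp(ae)$ identifies the homomorphisms $\beta:B\to G$ with the pairs $(s,e)\in G\times\cN_1$ such that $s^{p-1}=1$ and $\Ad(s)e=\xi^2e$.
\item[{\rm (ii)}] Given $\beta$, there is a cocharacter $\tau$ associated to $e$ and a homomorphism $\epsilon:\F_p^\times\to C_G(e)\cap C_G(\tau)$ such that $\beta(t(b))=\tau(b)\epsilon(b)$.
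\item[{\rm (iii)}] If $\psi$ is optimal, then $\psi|_X$ is $G$-completely reducible.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from (N3). The element $s$ has order prime to $p$ and permutes the cocharacters associated to $e$. By (N1) it fixes one of them, which gives (ii). If $\psi(X)$ lies in a parabolic subgroup $P$, then by (N3) so do the images of the upper and lower unipotent subgroups of $\SL_2(K)$. Thus $P$ contains the image of $\psi$, and (iii) follows from (N2).
\end{proof}

\subsection{An inequality}
The next lemma is the only case-by-case argument needed for Theorem \ref{t:main}.

\begin{lem}\label{l:min}
Let $M$ be a simple algebraic group in good characteristic $p\geqs5$. Let $e\in{\rm Lie}(M)$ be distinguished with $e^{[p]}=0$, and let $\tau$ be associated to $e$. Let $\omega\neq0$ be a rational cocharacter of a maximal torus containing the image of $\tau$, with $\la\alpha,\omega\ra\in\{0,\pm1\}$ for all roots $\alpha$. Then $(\tau,\omega)\leqs p|\omega|^2$, and equality is possible only if $M$ has type $A_{p-1}$.
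\end{lem}

\begin{proof}
Replacing $\tau$ and $\omega$ by their dominant conjugates does not decrease $(\tau,\omega)$. So we may assume that $\tau$ is dominant and $\omega$ is a minuscule fundamental coweight. If $M$ is classical, then the Jordan blocks of $e$ on the natural module have size at most $p$, and a block of size $k$ contributes the $\tau$-weights $k-1,k-3,\dots,1-k$.

In type $A_{n-1}$ the element $e$ is regular, so $n\leqs p$ and $(\tau,\omega)=n|\omega|^2$. In types $B_n$ and $D_n$ with $\omega=(1,0,\dots,0)$ we have $(\tau,\omega)\leqs p-1<p|\omega|^2$. In types $C_n$ and $D_n$ with $\omega=\frac12(1,\dots,1,\pm1)$, summing over the Jordan blocks gives
\[
(\tau,\omega)\leqs\tfrac14\sum_k\lfloor k^2/2\rfloor<\tfrac p8\sum_kk=\tfrac{pn}4=p|\omega|^2.
\]
Only $E_6$ and $E_7$ remain, where $|\omega|^2=\frac43$ and $\frac32$ respectively. If $\alpha_0$ is the highest root, then $p>\frac12\la\alpha_0,\tau\ra$ by (N2). The weighted Dynkin diagrams in \cite[Section 5.9]{Carter} give the values in Table \ref{tab}, and the inequality is strict in each case.
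\end{proof}

\begin{table}[h]
$$\begin{array}{l|ccc|cccccc}\hline
e&E_6&E_6(a_1)&E_6(a_3)&E_7&E_7(a_1)&E_7(a_2)&E_7(a_3)&E_7(a_4)&E_7(a_5)\\ \hline
(\tau,\omega)&16&12&8&27&21&17&15&11&9\\
\frac12\la\alpha_0,\tau\ra&11&8&5&17&13&11&9&7&5\\
\mbox{least $p$}&13&11&7&19&17&13&11&11&7\\ \hline
\end{array}$$
\caption{Distinguished nilpotent elements in $E_6$ and $E_7$}\label{tab}
\end{table}

\section{Rigidity}\label{s:rigid}

\begin{lem}\label{l:family}
Let $S$ be a connected variety and let $S\to\Hom(X,G)$, $r\mapsto\vp_r$, be a morphism such that $\beta=\vp_r|_B$ is independent of $r$. Then the $\vp_r$ are all conjugate.
\end{lem}

\begin{proof}
Replace each simple factor $\SL_n(K)$ of $G$ by $\GL_n(K)$; this does not affect conjugacy. The prime $p$ is very good for the other factors, so by \cite[Theorem 1.2]{BMRT} we have ${\rm Lie}(C_G(\beta))=\g^{\beta(B)}$.

The group $C_G(\beta)$ acts on $Z=\{\vp\mid\vp|_B=\beta\}$. A tangent vector to $Z$ at $\vp$ is a cocycle $X\to\g$ that vanishes on $B$. By (\ref{e:TI}) it is the coboundary of an element of $\g$, and this element is fixed by $B$. So the tangent space to $Z$ at $\vp$ is that of the orbit $C_G(\beta)\cdot\vp$. Hence all orbits in $Z$ are open, and the lemma follows.
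\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $\vp,\vp'$ be even, with conjugate restrictions to $B$ and to $C$. Then $\vp(-1)=\vp'(-1)$. Let $X$ act on $\bP^1$, with $B$ fixing $\infty$. The stabilizer $X_a$ of a point $a$ is conjugate to $B$ if $a\in\bP^1(\F_q)$, and to $C$ if $a\in\bP^1(\F_{q^2})\setminus\bP^1(\F_q)$. Otherwise it is $\{\pm1\}$. So for each $a$ there is $b_a\in G$ with
\[
\vp'(\gamma)=b_a\vp(\gamma)b_a^{-1}\qquad(\gamma\in X_a).
\]

\smallskip
\noindent\emph{Step 1. A rational intertwiner.} Let $E=K(\bP^1)$ and $F=E^X$, so that $E/F$ is Galois with group $\PSL_2(q)$. Twisting by $\vp$ defines an inner $F$-form $G_\vp$ of $G$. For $\{\pm1\}\leqs\Gamma\leqs X$ we have
\[
G_\vp(E^\Gamma)=\{g\in G(E)\mid g(\gamma v)=\vp(\gamma)g(v)\vp(\gamma)^{-1}\mbox{ for all }\gamma\in\Gamma\}.
\]
Since $F$ is the function field of a curve over $K$, we have $H^1(F,H)=1$ for every connected reductive $F$-group $H$. This is Steinberg's theorem, in the form given in \cite[8.6]{BS}. Taking $H=\bar G$ shows that $G_\vp$ is split. As $\vp(-1)=\vp'(-1)$, the map $\gamma\mapsto\vp'(\gamma)\vp(\gamma)^{-1}$ is a Galois cocycle for $G_\vp$. Taking $H=G_\vp$, we therefore find $\Theta\in G(E)$ with
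\[
\Theta(\gamma v)=\vp'(\gamma)\Theta(v)\vp(\gamma)^{-1}\qquad(\gamma\in X).
\]

\smallskip
\noindent\emph{Step 2. A family of bundles.} Let $A\subset\bP^1$ be a finite $X$-stable set containing $\infty$, outside which $\Theta$ is regular. Take one point $a$ from each $X$-orbit on $A$. The element $b_a^{-1}\Theta$ lies in $G_\vp(E^{X_a})$. This group is generated by its root subgroups, because $G_\vp$ is split and simply connected. Write $b_a^{-1}\Theta$ as a product of root elements, and multiply each parameter by an indeterminate $r$. We obtain
\[
g_{a,r}\in G_\vp(E^{X_a}[r])\qquad\mbox{with}\qquad g_{a,0}=1,\quad g_{a,1}=b_a^{-1}\Theta.
\]
Extend this to all points of $A$ by setting $g_{\gamma a,r}(\gamma v)=\vp(\gamma)g_{a,r}(v)\vp(\gamma)^{-1}$. This is well defined.

Let $\mathcal P$ be the $G$-bundle on $\bP^1\times\bA^1$ whose local sections are the rational maps $\sigma(v,r)$ into $G$ such that $\sigma$ is regular for $v\notin A$, and $g_{a,r}\sigma$ is regular along $v=a$ for each $a\in A$. It is obtained by gluing trivial bundles, since each $g_{a,r}$ is regular on a punctured neighbourhood of $a$ that is independent of $r$. The formula
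\[
(\gamma\sigma)(v,r)=\vp(\gamma)\sigma(\gamma^{-1}v,r)
\]
makes $\mathcal P$ an $X$-equivariant bundle. Its restriction $\mathcal P_0$ to $r=0$ is the trivial bundle, with $X$ acting through $\vp$. The map $\sigma\mapsto\Theta\sigma$ identifies $\mathcal P_1$ with the trivial bundle, with $X$ acting through $\vp'$. Evaluating $g_{\infty,r}\sigma$ at $v=\infty$ trivializes $\mathcal P$ along $\{\infty\}\times\bA^1$, and in this trivialization $B$ acts through $\vp|_B$ for every $r$.

\smallskip
\noindent\emph{Step 3. Conclusion.} Since $H^1(\bP^1,\cO_{\bP^1})=0$, the trivial bundle is an open point of the stack of $G$-bundles on $\bP^1$, and its automorphism group is $G$. Thus
\[
S=\{r\in\bA^1\mid\mathcal P_r\mbox{ is trivial as a $G$-bundle}\}
\]
is open, and the trivialization along $\{\infty\}\times S$ extends uniquely to $\bP^1\times S$. Morphisms $\bP^1\to G$ are constant, so the action of $X$ is now given by a morphism $r\mapsto\vp_r$ from $S$ to $\Hom(X,G)$, with $\vp_r|_B=\vp|_B$. The variety $S$ is connected and contains $0$ and $1$. Moreover $\vp_0=\vp$, and $\vp_1$ is conjugate to $\vp'$. Now apply Lemma \ref{l:family}.
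\end{proof}

\section{Restriction to a Borel subgroup}\label{s:green}

\begin{lem}\label{l:smooth}
The restriction map $\Hom(X,G)\to\Hom(B,G)$ is a smooth morphism of schemes. In particular, it is open.
\end{lem}

\begin{proof}
We use the infinitesimal criterion. Let $R'\to R$ be a surjection of local artinian $K$-algebras whose kernel $J$ is killed by the maximal ideal. Let $\vp:X\to G(R)$ be a homomorphism, and let $\beta':B\to G(R')$ lift $\vp|_B$. The kernel of $G(R')\to G(R)$ is the $KX$-module $M=\g\otimes J$.

The obstruction to lifting $\vp$ lies in $H^2(X,M)$ and vanishes on $B$, so it is zero by (\ref{e:TI}). Let $\vp'$ be a lift. Then $\beta'$ and $\vp'|_B$ differ by a cocycle $B\to M$. This cocycle extends to $X$, by (\ref{e:TI}) and because coboundaries extend. Altering $\vp'$ by the extension gives a lift of $\vp$ that restricts to $\beta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:green}]
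Let $\mathcal U$ be the set of homomorphisms with semisimplification $\sigma$. If $\vp\in\mathcal U$, then $\sigma$ lies in the closure of $G\cdot\vp$. Hence $\sigma|_B$ lies in the closure of $G\cdot\vp|_B$, and the map is well defined.

In the same way, $\vp|_C$ is conjugate to $\sigma|_C$, because the orbits in $\Hom(C,G)$ are closed. In particular $\vp$ is even. Injectivity now follows from Theorem \ref{t:rigid}.

By Proposition \ref{p:git} and Lemma \ref{l:smooth}, the image of $\mathcal U$ in $\Hom(B,G)$ is open. It is $G$-stable and contains $\sigma|_B$, so it contains every orbit that has $\sigma|_B$ in its closure. This proves surjectivity.
\end{proof}

\section{Completely reducible homomorphisms}\label{s:irr}

In this section $q=p\geqs5$. Our aim is the following.

\begin{thm}\label{t:cr}
Every even $G$-completely reducible homomorphism $\vp:X\to G$ is conjugate to $\psi_e|_X$ for some $e\in\cN_1$.
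\end{thm}

The image of $\vp$ is an irreducible subgroup of the derived group of a Levi subgroup. That derived group is simply connected, and $p$ is good for it. So by (N4) we may and do assume that $\vp$ is $G$-irreducible. Let $e$, $\tau$ and $\epsilon$ be attached to $\vp|_B$ as in Lemma \ref{l:B}.

\subsection{A covariant}
Let $X$ act on $K^2$, with coordinates $x,y$, so that $u(a)(x,y)=(x+ay,y)$. Put
\[
\pi=x^p-xy^{p-1},\qquad I=\pi^{p-1}+y^{p(p-1)}.
\]
By Dickson's theorem, $K[x,y]^U=K[y,\pi]$ and $K[x,y]^X=K[y\pi,I]$. Consider the normal surface
\[
\Sigma=\{(x,y,\delta)\mid\delta^2=y\pi\},
\]
where $X$ acts trivially on $\delta$. Its quotient $Y=\Sigma/X$ is the affine plane with coordinates $\delta$ and $I$. Define open sets $\Sigma^\times=\{\delta\neq0\}$ and $\Sigma_1=\{\pi\neq0\}$. Then $\Sigma_1$ is the union of $\Sigma^\times$ and the curve $\{y=\delta=0,\ x\neq0\}$, and the $X$-translates of $\Sigma_1$ cover $\Sigma\setminus\{0\}$. The diagonalizable group
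\[
D=\{(\lambda,\kappa)\in K^\times\times K^\times\mid\kappa^2=\lambda^{p+1}\}\cong K^\times\times\{\pm1\}
\]
acts on $\Sigma$ by $(x,y,\delta)\mapsto(\lambda x,\lambda y,\kappa\delta)$, and this action commutes with that of $X$.

Define $\Psi:\Sigma^\times\to G$ by
\begin{equation}\label{e:Psi}
\Psi=\exp\big((x/y)e\big)\,\tau(\delta/y)=\tau(\pi/\delta)\,\exp\big((x/\pi)e\big).
\end{equation}
For $v\in\Sigma^\times$, $a\in\F_p$, $b\in\F_p^\times$ and $d=(\lambda,\kappa)\in D$, direct substitution gives
\begin{equation}\label{e:Psieq}
\begin{split}
\Psi(u(a)v)&=\vp(u(a))\Psi(v),\\
\Psi(t(b)v)&=\vp(t(b))\Psi(v)\epsilon(b)^{-1},\\
\Psi(dv)&=\Psi(v)\tau(\kappa/\lambda).
\end{split}
\end{equation}

\begin{lem}\label{l:Phi}
There is a morphism $\Phi:\Sigma^\times\to G$ and a homomorphism $m:D\to G$ such that
\[
\Phi(\gamma v)=\vp(\gamma)\Phi(v)\quad(\gamma\in X),\qquad\Phi(dv)=\Phi(v)m(d)\quad(d\in D),
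\]
and such that $\Theta=\Psi^{-1}\Phi$ extends to a morphism $\Sigma_1\to G$.
\end{lem}

\begin{proof}
For $W$ \'etale over $Y\setminus\{0\}$, let $\mathcal P(W)$ be the set of morphisms $\Phi:\Sigma^\times\times_YW\to G$ such that $\Phi\circ\gamma=\vp(\gamma)\Phi$ for all $\gamma\in X$, and $\Psi^{-1}\Phi$ extends to $\Sigma_1\times_YW$. The group $G(W)$ acts on $\mathcal P(W)$ on the right. If $\Phi,\Phi'\in\mathcal P(W)$, then $\Phi^{-1}\Phi'$ is $X$-invariant and regular on $\Sigma\times_YW$, so it lies in $G(W)$.

Now take $W=\Sigma_1/U={\rm Spec}\,K[\pi^{\pm1},\delta]$. Here $y=\delta^2/\pi$, so $\partial I/\partial\pi=-\pi^{p-2}$ and $W$ is an \'etale cover of $Y\setminus\{0\}$. The normal variety $\Sigma\times_YW$ is the disjoint union of the components $\{(\gamma v,Uv)\mid v\in\Sigma_1\}$, for $\gamma U\in X/U$. By (\ref{e:Psieq}) we can define
\[
\Phi(\gamma v,Uv)=\vp(\gamma)\Psi(v).
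\]
The component indexed by $\gamma U$ contains points of $\Sigma_1\times_YW$ with $\delta=0$ only if $\gamma\in B$. For $\gamma=t(b)$, the function $\Psi^{-1}\Phi$ is the constant $\epsilon(b)$ on this component. Hence $\Phi\in\mathcal P(W)$, and $\mathcal P$ is a $G$-torsor on $Y\setminus\{0\}$.

By (\ref{e:Psieq}), composition with the elements of $D$ makes $\mathcal P$ equivariant for $D$. A torsor under a reductive group extends uniquely across a point of a smooth surface \cite[Th\'eor\`eme 6.13]{CTS}. So $\mathcal P$ extends to a $D$-equivariant torsor on $Y$, whose total space is affine and smooth over $Y$.

Choose a point in the fibre over $0$. It is fixed by the action of $D$ after twisting by a suitable homomorphism $m:D\to G$. By smoothness and the linear reductivity of $D$, this point extends to an equivariant section over the formal neighbourhood of $0$. Since $D^\circ$ has positive weights on $\delta$ and $I$, such a section sends homogeneous functions to polynomials. It is therefore a section over $Y$, and it gives the required $\Phi$.
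\end{proof}

\begin{lem}\label{l:eta}
We can choose $\Phi$ so that, for some cocharacter $\eta$ commuting with $\tau$,
\[
m(\lambda,\kappa)=\tau(\kappa/\lambda)\,\eta(\lambda^p),\qquad\epsilon(b)=\eta(b)\quad(b\in\F_p^\times).
\]
\end{lem}

\begin{proof}
The map $\Theta$ is $U$-invariant, so it is a function of $(\pi,\delta)\in K^\times\times K$. Let $\eta(\pi)$ be its value at $\delta=0$. Multiplying $\Phi$ on the right by a constant, and conjugating $m$ accordingly, we may assume that $\eta(1)=1$. The elements $t(b)$ and $(\lambda,\kappa)$ multiply $\pi$ by $b$ and $\lambda^p$ respectively. So (\ref{e:Psieq}) gives
\[
\eta(b)=\epsilon(b),\qquad\eta(\lambda^p)=\tau(\kappa/\lambda)^{-1}m(\lambda,\kappa).
\]
It remains to show that $m$ commutes with $\tau$, for then $\eta$ is a cocharacter commuting with $\tau$.

Let $D_0\cong\mu_p\times\mu_2$ be the subgroup scheme of $D$ defined by $\lambda^p=1$. On $D_0$ we have $m=\tau(\kappa/\lambda)$. The character $(\kappa/\lambda)^j$ is trivial on $D_0$ only if $2p$ divides $j$. By (N2), the fixed points of $m(D_0)$ on $\g$ are therefore just $\g(0)$, and the connected centralizer of $m(D_0)$ is $C_G(\tau)$. It follows that $m(D^\circ)\leqs C_G(\tau)$. As $D=D^\circ D_0$, we are done.
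\end{proof}

\subsection{A consequence of irreducibility}
Define
\[
\omega=-\frac{\eta}{p-1},\qquad\nu=\frac\tau2-p\,\omega.
\]
By Lemma \ref{l:eta}, the cocharacter $\mu(\lambda)=m(\lambda,\lambda^{(p+1)/2})$ is equal to $(p-1)\nu$.

\begin{lem}\label{l:bound}
We have $|\nu|\leqs|\tau/2|$, and $|\la\alpha,\nu\ra|\leqs p-1$ for all roots $\alpha$.
\end{lem}

\begin{proof}
Let $V$ be a finite-dimensional $G$-module and let $N$ be the largest weight of $\tau$ on $V$. We claim that every weight $a$ of $\mu$ on $V$ satisfies
\begin{equation}\label{e:claim}
a\geqs-N(p-1)/2.
\end{equation}
Choose an eigenvector $v_0$ for $m(D)$ with $\mu$-weight $a$. Replacing $(V,v_0)$ by $(V\otimes V,v_0\otimes v_0)$, we may assume that $N$ is even and that $m(1,-1)$ fixes $v_0$.

Put $Z=\delta^N\Phi v_0$. By (\ref{e:Psi}) and Lemma \ref{l:Phi}, the component of $Z$ in $V(j)$ is $\delta^{N-j}$ times a regular function on $\Sigma_1$. So $Z$ is regular on $\Sigma_1$, and by $X$-equivariance it is regular on $\Sigma\setminus\{0\}$. It is also invariant under $\delta\mapsto-\delta$. Thus $Z$ is a non-zero $X$-equivariant polynomial map $K^2\to V$, homogeneous of degree $n=a+N(p+1)/2$. Write
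\[
Z=\sum_{i=0}^nx^{n-i}y^iZ_i.
\]
Since $\delta^2=y\pi$, the divisibility just noted shows that $Z_i\in V(\geqs N-2i)$. The span of the $Z_i$ is $\vp(X)$-stable. Moreover, if $w\in X$ interchanges the coordinates up to sign, then $\vp(w)Z_i=\pm Z_{n-i}$.

Suppose that the tuple $(Z_0,\dots,Z_n)\in V^{n+1}$ is unstable for $G$. Kempf's theorem \cite{Kempf} attaches to it a canonical proper parabolic subgroup $P$. This depends only on the span of the $Z_i$, because the rate at which a cocharacter contracts the tuple depends only on the span. So $\vp(X)\leqs N_G(P)=P$, contrary to irreducibility.

Hence some non-constant $G$-invariant polynomial $f$ on $V^{n+1}$ is non-zero at $(Z_0,\dots,Z_n)$. We may take $f$ to be multihomogeneous, of degrees $k_0,\dots,k_n$. It is also non-zero at $(Z_n,\dots,Z_0)$, by invariance under $\vp(w)$. Apply $\tau(b)$ to each of these two tuples and let $b\to0$. We obtain
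\[
\sum_ik_i(N-2i)\leqs0,\qquad\sum_ik_i(N-2n+2i)\leqs0.
\]
Adding gives $n\geqs N$, which is (\ref{e:claim}).

For $V=\g$, the claim and (N2) give the second assertion of the lemma. Next take $V$ irreducible, with highest weight proportional to the dominant conjugate of $-\nu$ under the identification given by $(\,,\,)$. Then the claim and the Cauchy--Schwarz inequality give $|\nu|^2\leqs|\nu|\,|\tau/2|$.
\end{proof}

\subsection{Vanishing of $\eta$}

\begin{lem}\label{l:zero}
We have $\eta=0$.
\end{lem}

\begin{proof}
Let $H=C_G(\eta(\xi))^\circ$, which contains the images of $\tau$ and $\eta$. Since $\eta(\xi)=\epsilon(\xi)$ fixes $e$, we have $e\in{\rm Lie}(H)$. The roots of $H$ are the roots $\alpha$ of $G$ with $\la\alpha,\omega\ra\in\Z$. By (N2) and Lemma \ref{l:bound},
\[
p\,|\la\alpha,\omega\ra|\leqs\tfrac12|\la\alpha,\tau\ra|+p-1\leqs2p-2.
\]
So $\la\alpha,\omega\ra\in\{0,\pm1\}$ for every root $\alpha$ of $H$, and $\la\alpha,\omega\ra=0$ if also $\la\alpha,\tau\ra=0$. In particular, $\eta$ is central in $C_H(\tau)$.

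Let $S$ be a maximal torus of $C_H(e)\cap C_H(\tau)$ and put $M=C_H(S)$. Then $M$ has maximal rank in $G$, and it contains the images of $\tau$ and $\eta$. By (N1) and (N4), the element $e$ is distinguished in ${\rm Lie}(M)$ and $\tau$ is associated to it in $M$. In particular $\tau$ takes values in $[M,M]$. Let $M_1,\dots,M_k$ be the simple factors of $M$; the prime $p$ is good for each of them. Decompose
\[
\tau=\tau_1+\dots+\tau_k,\qquad\omega=\omega_0+\omega_1+\dots+\omega_k
\]
accordingly, with $\omega_0$ central in $M$. By Lemma \ref{l:bound},
\[
0\geqs|\nu|^2-|\tau/2|^2=p^2|\omega_0|^2+p\sum_{i=1}^k\big(p|\omega_i|^2-(\tau_i,\omega_i)\big).
\]
Lemma \ref{l:min} now shows that $\omega_0=0$, and that $M_i$ has type $A_{p-1}$ whenever $\omega_i\neq0$.

Let $Q$ be the coroot lattice of $M$ and let $\Lambda$ be the cocharacter lattice of a maximal torus of $M$. Since $G$ is simply connected and $p$ is good, $\Lambda/Q$ has no $p$-torsion \cite{St}. Suppose $\omega\neq0$. Each non-zero $\omega_i$ is conjugate to a fundamental coweight of $A_{p-1}$, so $\omega$ has order $p$ modulo $Q$. The same is then true of $\eta=-(p-1)\omega\in\Lambda$, a contradiction.
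\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cr}]
Let $\psi$ be the optimal homomorphism defined by $e$ and $\tau$. By Lemmas \ref{l:eta} and \ref{l:zero} we have $\epsilon=1$. So $\vp|_B=\psi|_B$, and in particular $\psi|_X$ is even.

Let $c$ generate $C$. It has an eigenvector in $K^2$ whose eigenvalue $\zeta$ has order $p+1$. This eigenvector lies on no $\F_p$-rational line, so it lifts to a point $v\in\Sigma^\times$. We have $(\zeta,1)\in D$ and $cv=(\zeta,1)v$. Therefore
\[
\vp(c)\Phi(v)=\Phi(v)\,m(\zeta,1)=\Phi(v)\,\tau(\zeta^{-1}).
\]
As $c$ is conjugate to $t(\zeta^{-1})$ in $\SL_2(K)$, it follows that $\vp(c)$ is conjugate to $\psi(c)$. By Theorem \ref{t:rigid}, $\vp$ is conjugate to $\psi|_X$, and by (N1) $\psi$ is conjugate to $\psi_e$.
\end{proof}

\section{Proof of Theorem \ref{t:main} and its corollaries}\label{s:final}

Throughout this section $q=p\geqs5$.

\begin{proof}[Proof of Theorem \ref{t:main}]
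By Theorem \ref{t:cr} and Lemma \ref{l:B}(iii), the maps $\psi_e|_X$ with $e\in\mathcal E$ represent the classes of even $G$-completely reducible homomorphisms. No two of them are conjugate, since the class of $\psi_e(u(1))=\exp(e)$ determines the orbit of $e$.

Fix $e\in\mathcal E$, and view homomorphisms $B\to G$ as pairs, as in Lemma \ref{l:B}(i). If the closure of the class of a pair $(s,f)$ contains $(s_e,e)$, then $s$ is conjugate to $s_e$, because semisimple classes are closed. The variety of all pairs with $s$ conjugate to $s_e$ is the homogeneous bundle $G\times^{C_G(s_e)}\cN(e)$. Its $G$-orbits, with their closure relations, correspond to the $C_G(s_e)$-orbits on $\cN(e)$. So the classes of homomorphisms $B\to G$ whose closure contains $\psi_e|_B$ correspond to the elements of $\Omega(e)$. Parts (i) and (ii) now follow from Theorem \ref{t:green}.

The homomorphism $\psi_e|_X$ corresponds to the orbit of $e$. It lies in a proper Levi subgroup if and only if $e$ is not distinguished. This gives (iii).

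For (iv), we must show that $\vp\circ\theta$ is conjugate to $\vp$ for every even $\vp$ and every automorphism $\theta$ of $X$. It suffices to treat conjugation by ${\rm diag}(\xi,1)$. This replaces the pair $(s,f)$ defined by $\vp|_B$ with $(s,\xi f)$. The two pairs are conjugate under $\tau(\sqrt\xi)$, where $\tau$ is given by Lemma \ref{l:B}(ii). Also, a generator of $C$ has the same trace as its image under $\theta$, so these two elements are conjugate in $X$. Now apply Theorem \ref{t:rigid}.
\end{proof}

Now let $G$ be simple. Fix a Borel subgroup $B_G$ and a maximal torus $T\leqs B_G$. For a standard Levi subgroup $L$, let $w_L$ be the longest element of its Weyl group and let $\tau_L$ be the sum of its positive coroots. We have $\tau_L=\frac12(\tau_G-w_L\tau_G)$, so for every root $\alpha$,
\begin{equation}\label{e:ht}
\la\alpha,\tau_L\ra=\hgt(\alpha)-\hgt(w_L\alpha).
\end{equation}

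\begin{proof}[Proof of Corollary \ref{c:jm}]
Let $\vp$ be even and let $P=QL$ be a minimal parabolic subgroup containing its image, which we may take to be standard. By Theorem \ref{t:cr}, the projection of $\vp$ to $L$ is the restriction of an optimal homomorphism $\psi$ into $[L,L]$. We may assume that the cocharacter $\tau$ of $\psi$ takes values in $T$ and is $L$-dominant. Its values on the simple roots of $L$ are at most $2$, so $\tau_L-\tau$ is also $L$-dominant.

The group $Q$ has a central series whose factors are $L$-modules \cite{ABS}. If $\alpha$ is a highest weight of one of these, then $\alpha$ and $w_L\alpha$ are positive roots. So (\ref{e:ht}) gives
\[
\la\alpha,\tau\ra\leqs\la\alpha,\tau_L\ra\leqs h-2<p-3.
\]
Thus every $X$-composition factor of these modules has highest weight less than $p-3$. Such simple modules have trivial first cohomology \cite{Alp}. Hence $H^1(X,Q)$ is trivial and $\vp$ is conjugate to $\psi|_X$. Since $p\geqs h$, every nilpotent element lies in $\cN_1$, and Theorem \ref{t:main} completes the proof.
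\end{proof}

\begin{proof}[Proof of Corollary \ref{c:reg}]
By Theorem \ref{t:main}(iv) it is enough to count classes of even homomorphisms. Suppose that $\vp(u(1))=\exp(f)$ is regular. We may assume that $B_G$ is the unique Borel subgroup containing this element, and that $s=\vp(t(\xi))$ lies in $T$. A minimal parabolic subgroup $P$ containing $\vp(X)$ is then standard; let $L$ be its standard Levi factor. The projection of $\vp$ to $L$ is irreducible and contains a regular unipotent element of $L$. By Theorem \ref{t:cr} it is the restriction of the optimal homomorphism of a regular nilpotent element of ${\rm Lie}(L)$. Reducing modulo the unipotent radical of $B_G$, we find that $s=\tau_L(\xi)$.

We first show that $L$ determines the class of $\vp$. Since $f$ is regular, the element $\epsilon(\xi)$ in Lemma \ref{l:B}(ii) is central in $G$. It is therefore an invariant of the class of $\vp$, and it equals
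\[
z_L=\tau_L(\xi)\tau_G(\xi)^{-1}.
\]
So $L$ determines the class of $\vp|_B$. It also determines the semisimplification of $\vp$, and Theorem \ref{t:green} applies. The case $L=G$ gives the class of $\psi_f|_X$. This is the only class lying in a subgroup of type $A_1$, by \cite[Proposition 2.11(ii) and Remark 1(a)]{BT}.

Now suppose $L\neq G$. The element $f$ has a non-zero component in every simple root space, so $\alpha(s)=\xi^2$ for all simple roots $\alpha$. If $\alpha$ is not a root of $L$, then (\ref{e:ht}) gives $\hgt(w_L\alpha)\equiv-1\pmod{p-1}$. But $1\leqs\hgt(w_L\alpha)\leqs h-1\leqs p-1$, so
\begin{equation}\label{e:p-2}
\hgt(w_L\alpha)=p-2\quad\mbox{for every simple root $\alpha$ outside $L$.}
\end{equation}
In particular $p\leqs h+1$, which proves (i).

If $p=h+1$, then (\ref{e:p-2}) says that $w_L\alpha$ is the highest root. This holds if and only if $\alpha$ is the only simple root outside $L$ and has coefficient $1$ in the highest root. If $p=h$, then $h$ is odd and $G$ has type $A_{p-1}$. In this case (\ref{e:p-2}) holds if and only if the simple roots outside $L$ are the two end nodes.

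Conversely, suppose that $L$ satisfies (\ref{e:p-2}). Let $e$ be the sum of the simple root vectors of $L$, and let $f$ be the sum of all the simple root vectors. The cocharacter $\tau_L$ is associated to $e$, and it takes only the values $2$ and $3-p$ on simple roots. So $e$ is even, and we may take $s_e=\tau_L(\xi)$. Then $f\in\cN(e)$, and $e$ lies in the closure of $T\cdot f$. By Theorem \ref{t:main} there is a homomorphism with semisimplification $\psi_e|_X$ and $\vp(u(1))=\exp(f)$, and its invariant $\epsilon(\xi)$ is $z_L$. This proves (iii).

Finally, let $p=h+1$ and let $\varpi$ be the minuscule coweight corresponding to $L$. Then $\tau_L-\tau_G=-(p-1)\varpi$. A cocharacter of $T$ is trivial at $\xi$ only if it is divisible by $p-1$, and the minuscule coweights represent the non-zero cosets of the coroot lattice in the coweight lattice. Hence the elements $z_L$ are distinct and non-trivial. So the $|Z(G)|-1$ choices of $L$ give distinct classes, and (ii) follows.
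\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp} J.L. Alperin, \emph{Local representation theory}, Cambridge University Press, 1986.

\bibitem{ABS} H. Azad, M. Barry and G.M. Seitz, \emph{On the structure of parabolic subgroups}, Comm. Algebra \textbf{18} (1990), 551--562.

\bibitem{BBMR} M. Bate, S. B\"ohm, B. Martin and G. R\"ohrle, \emph{On good $A_1$ subgroups, Springer maps, and overgroups of distinguished unipotent elements in reductive groups}, arXiv:2407.16379.

\bibitem{BMR} M. Bate, B. Martin and G. R\"ohrle, \emph{A geometric approach to complete reducibility}, Invent. Math. \textbf{161} (2005), 177--218.

\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle and R. Tange, \emph{Complete reducibility and separability}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4283--4311.

\bibitem{BS} A. Borel and T.A. Springer, \emph{Rationality properties of linear algebraic groups II}, T\^ohoku Math. J. \textbf{20} (1968), 443--497.

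\bibitem{BT} T.C. Burness and D.M. Testerman, \emph{$A_1$-type subgroups containing regular unipotent elements}, arXiv:1706.05212.

\bibitem{Carter} R.W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979), 105--134.

\bibitem{Craven} D.A. Craven, \emph{Maximal $\PSL_2$ subgroups of exceptional groups of Lie type}, Mem. Amer. Math. Soc. \textbf{276} (2022).

\bibitem{FR} R. Fowler and G. R\"ohrle, \emph{On cocharacters associated to nilpotent elements of reductive groups}, Nagoya Math. J. \textbf{190} (2008), 105--128.

\bibitem{Hein} J. Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. \textbf{347} (2010), 499--528.

\bibitem{Jan} J.C. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie theory, Progr. Math. \textbf{228}, Birkh\"auser, 2004, 1--211.

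\bibitem{Kempf} G.R. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{Levy} P. Levy, \emph{Vinberg's $\theta$-groups in positive characteristic and Kostant--Weierstrass slices}, Transform. Groups \textbf{14} (2009), 417--461.

\bibitem{LS} M.W. Liebeck and G.M. Seitz, \emph{On the subgroup structure of exceptional groups of Lie type}, Trans. Amer. Math. Soc. \textbf{350} (1998), 3409--3482.

\bibitem{Lus} G. Lusztig, \emph{Homomorphisms of the alternating group $A_5$ into reductive groups}, J. Algebra \textbf{260} (2003), 298--322.

\bibitem{Martin} B.M.S. Martin, \emph{Reductive subgroups of reductive groups in nonzero characteristic}, J. Algebra \textbf{262} (2003), 265--286.

\bibitem{McN} G.J. McNinch, \emph{Optimal $\SL(2)$-homomorphisms}, Comment. Math. Helv. \textbf{80} (2005), 391--426.

\bibitem{Seitz} G.M. Seitz, \emph{Unipotent elements, tilting modules, and saturation}, Invent. Math. \textbf{141} (2000), 467--502.

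\bibitem{ST1} G.M. Seitz and D.M. Testerman, \emph{Extending morphisms from finite to algebraic groups}, J. Algebra \textbf{131} (1990), 559--574.

\bibitem{ST2} G.M. Seitz and D.M. Testerman, \emph{Subgroups of type $A_1$ containing semiregular unipotent elements}, J. Algebra \textbf{196} (1997), 595--619.

\bibitem{Slo} P. Slodowy, \emph{Two notes on a finiteness problem in the representation theory of finite groups}, in Algebraic groups and Lie groups, Cambridge University Press, 1997, 331--348.

\bibitem{Sob} P. Sobaje, \emph{Springer isomorphisms in characteristic $p$}, Transform. Groups \textbf{20} (2015), 1141--1153.

\bibitem{St} R. Steinberg, \emph{Torsion in reductive groups}, Adv. Math. \textbf{15} (1975), 63--92.

\bibitem{T} D.M. Testerman, \emph{$A_1$-type overgroups of elements of order $p$ in semisimple algebraic groups and the associated finite groups}, J. Algebra \textbf{177} (1995), 34--76.

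\end{thebibliography}

\end{document}
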